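# Computing the crossing number of a knot is NP-hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that deciding whether a knot in $S^3$ has crossing number at most $k$ is NP-hard, even for hyperbolic fibered knots. Hardness was previously known only for links with unboundedly many components. The main step is a rigidity theorem for the minimal diagrams of certain highly twisted fibered knots. It lets us bound the crossing number of a knot from below by the linking numbers of an associated link.

## 1. Introduction

The crossing number $c(K)$ is the least number of crossings in a diagram of $K$. The breadth of the Jones polynomial is a lower bound for $c(K)$, and it is sharp for alternating knots by the Kauffman–Murasugi–Thistlethwaite theorem. Diao, Hetyei and Hinson [DHH] developed substitution formulas for the Jones polynomials of large non-alternating knots, in part to estimate their crossing numbers. The underlying question is whether the crossing number of a knot can be computed efficiently by any method.

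The best previous result is due to de Mesmay, Schaefer and Sedgwick [MSS]: the crossing number of *links* is NP-hard. Their proof rests on linking numbers and needs unboundedly many components. They ask whether the number of components can be made logarithmic or constant, and they note that no lower bound was known for knots. For comparison, the genus problem for knots in $S^3$ lies in NP ∩ coNP [AHT, La].

We answer their question.

**Theorem 1.** *Given a diagram of a knot $K$ and an integer $k$, it is NP-hard to decide whether $c(K)\le k$.*

*More precisely, there is $\varepsilon>0$ such that the following holds for every fixed $\mu\ge1$. Given $k$ and a $t$-crossing diagram of a hyperbolic fibered link $K$ with exactly $\mu$ components, it is NP-hard to distinguish $c(K)\le k$ from $c(K)\ge k+t^{\varepsilon}$.*

The reduction is deterministic and many-one. Hence, unless NP = coNP, no system of polynomial-size, efficiently checkable certificates gives sharp lower bounds for the crossing numbers of all knots. We do not claim that the problem lies in NP.

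**Outline.** We encode a graph crossing problem in a link, and fuse its components into a knot $K$ by long twist regions. The difficulty is that a minimal diagram of $K$ might bear no relation to the link. We overcome this in three steps.

1. The Jones polynomial forces every minimal diagram to contain a long twist region.
2. Results on Seifert genus place that region on the fiber surface.
3. An analysis of the monodromy identifies it with one of the regions we inserted.

We can then undo the fusion inside the diagram, keeping exact count of the crossings.

Throughout, $C_0,C_1,C_2$ and all implied constants are absolute.

## 2. Known results

For an oriented link $L$, let $d(L)$ be the minimum of $-\chi(S)$ over Seifert surfaces $S$ without closed components. A minimizer is *taut*.

**(T1)** [ST, Theorem 1.4] For a skein triple, the maximum of $d(L_+)$, $d(L_-)$, $d(L_0)+1$ is attained at least twice.

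**(T2)** [ST, HS; see also BIRS, §4] If an orientation-compatible band surgery on $L$ decreases $d$, then some taut surface for $L$ contains the band.

**(T3)** A taut surface of a fibered link is isotopic to the fiber. A plumbing of fiber surfaces is a fiber surface, and its monodromy is the product of their monodromies [St, Ga].

A *parallel twist region* is an oriented two-strand braid $\sigma^{\pm\ell}$. Its *standard surface* consists of two discs joined by $\ell$ half-twisted bands. Suppose a fiber $F$ with monodromy $h$ meets a ball in this surface. The bigons between the bands give product discs. So the cocores $b_0,\dots,b_{\ell-1}$ of the bands, numbered in a suitable direction, satisfy

$$h(b_k)\simeq b_{k+1},\qquad \operatorname{var}(b_k)=\pm[\text{the curve through bands }k,k+1]. \tag{1}$$

Here isotopies of arcs may slide endpoints along $\partial F$, and $\operatorname{var}:H_1(F,\partial F)\to H_1(F)$ is the map $x\mapsto h(x)-x$.

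**(T4)** [Ka] Let $D$ have $c$ crossings, writhe $w$, and $s_B$ circles in its all-$B$ state. The Jones polynomial, in the form $(-A^3)^{-w}\langle D\rangle$, has lowest degree at least $-3w-c-2s_B+2$.

Write $i(\cdot,\cdot)$ for geometric intersection number, and say that $u$ *misses* $v$ if $i(u,v)=0$. Write $t_E$ for the product of the positive Dehn twists about the components of a multicurve $E$.

**(T5)** [FM, Proposition 3.4] $\ \big|\,i(t_E^{\pm1}u,v)-\sum_{e\subset E}i(u,e)\,i(e,v)\big|\le i(u,v)$.

**(T6)** For curves, or sets of curves, $u,v$ crossing a curve $z$, let $d_z(u,v)$ be the diameter of the union of their projections to the annular complex of $z$ [MM]. It is natural under mapping classes and satisfies the triangle inequality. For curves $u,v$:

- (a) $d_z(u,v)\le i(u,v)+1$.
- (b) If $z$ is a component of a multicurve $Z$, then $d_z(u,t_Z^nu)\ge|n|-O(1)$.
- (c) If $u,z,z'$ cross pairwise and $d_z(u,z')\ge10$, then $d_{z'}(u,z)\le4$. This is Behrstock's inequality with Leininger's constants [Be; Ma, Lemma 2.13].
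- (d) Only finitely many $z$ satisfy $d_z(u,v)\ge10$ [BBF, Lemma 5.3].

We apply (T5) and (T6) to proper arcs by doubling the surface along its boundary.

## 3. The links $J(N)$

Let $\beta$ be a pure braid on $p\ge2$ strands, given by a word of length $|\beta|$. Close it about an axis $U$, with angular coordinate $\theta$. In one page the strands lie in a row, along a segment $\rho$ that starts on $U$. Put $n=C_0(|\beta|+p)$.

### Doubling the strands

Identify a neighbourhood of the $j$th strand with $D^2\times S^1$, using framing $n$ and the coordinate $\theta$. Replace the strand by the two curves $\{\pm\frac12\}\times S^1$. Call them $x_j,y_j$, so that the order along $\rho$ is $x_1,y_1,x_2,y_2,\dots$. Let $J=U\cup\bigcup_j(x_j\cup y_j)$. Then $|\operatorname{lk}(x_j,y_j)|=n$.

The link $J$ is fibered. To see this, choose $f:D^2\setminus\{\pm\frac12\}\to\mathbb R/2\pi\mathbb Z$ that winds $+1$ and $-1$ times around the two punctures and vanishes outside a thin lens joining them. In each $D^2\times S^1$, replace $\theta$ by $\theta+f$. This is a fibration, transverse to $\partial_\theta$. Its fiber $P$ is a disc with $2p$ holes, and it agrees with the page wherever $f=0$.

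Let $\hat x_j,\hat y_j\subset P$ be the *hole curves*, parallel to $x_j,y_j$. Let $z_j$ be the curve $\partial D^2$ enclosing both, and put $Z=\bigcup_jz_j$.

Near a hole, a meridian differs from an orbit of $\partial_\theta$ by plus or minus the boundary of the fiber. The signs at $x_j$ and $y_j$ are opposite. Hence the monodromy is

$$h_P=\tilde\beta\;t_Z^{\pm n}\prod_j\big(t_{\hat x_j}t_{\hat y_j}^{-1}\big)^{\pm1},$$

where $\tilde\beta$ is the zero-framed braid, supported outside the discs bounded by $Z$.

### Adding twist regions

Put $x_0=y_0=U$. For $1\le j\le p$, join $x_{j-1}$ to $x_j$ by an arc in the page just on one side of $\rho$. Join $y_{j-1}$ to $y_j$ by an arc just on the other side. Choose these arcs to avoid the lenses, so that they lie in $P$, and call them $\alpha_1,\dots,\alpha_{2p}$.

The $\alpha_i$ are disjoint and form a tree on the components of $J$. Each crosses $Z$, and crosses each $z_j$ at most once.

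Let $N=(N_1,\dots,N_{2p})$ with all $N_i\ge3$, and put $|N|=\sum N_i$. Let $T_i$ be the fiber of the positive torus link $T(2,N_i)$. It consists of two discs joined by bands numbered modulo $N_i$, in the same cyclic order on both discs.

Plumb $T_i$ to $P$ so that band $0$ is the plumbing square and has core $\alpha_i$. Call the result $F=F(N)$, and put $J(N)=\partial F$. Equivalently, view $\alpha_i$ as the cocore of a positive crossing $\sigma$ of $J$, and replace $\sigma$ by $\sigma^{N_i}$.

We record three facts.

- The surface $F$ is a fiber, so $d(J(N))=|N|-1$.
- The number of components of $J(N)$ is one more than the number of odd $N_i$. If all $N_i$ are odd, the linking numbers are those of $J$, except that the pair joined by $\alpha_i$ gains $(N_i-1)/2$.
- There is an integer $m=O(|\beta|+np)$, independent of $N$, with $m\ge2p$, such that $J(N)$ has a diagram $D_0$ consisting of the regions $\sigma^{N_i}$ and at most $m$ other crossings.

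### The monodromy

For $1\le k\le N_i-1$, let $a_{i,k}$ be the cocore of band $k$ of $T_i$. Let $e_{i,k}$ be the closed curve through bands $k-1$ and $k$, and put $E_k=\bigcup_ie_{i,k}$.

With the bands numbered in the appropriate direction, $T_i$ has monodromy $t_{e_{i,1}}\cdots t_{e_{i,N_i-1}}$. This is freely isotopic to the map that exchanges the two discs and advances every band by one. Let $h_T$ be the product of these maps over $i$. Choosing the side of the plumbing suitably, $F$ has monodromy

$$h=h_Th_P.$$

We have $h_Te_{i,k}=e_{i,k+1}$ for all $k$, and $ha_{i,k}\simeq h_Ta_{i,k}\simeq a_{i,k+1}$ for $1\le k\le N_i-2$. Since $Z$ meets $T_i$ only in band $0$,

$$hZ=h_TZ=t_{E_1}Z,\qquad h_T^{-1}Z=t_{E_0}^{-1}Z. \tag{2}$$

**Lemma 2.** *The curves $z_j$ and $hz_{j'}$ cross whenever $|j-j'|\le1$. If $C_0$ is large enough, then $d_{z_j}(h^{-1}Z,hZ)\ge50$ for all $j$ and $N$.*

*Proof.* By (2) and (T5), $i(z_j,hz_{j'})$ is the number of arcs $\alpha_i$ crossing both $z_j$ and $z_{j'}$. This is positive when $|j-j'|\le1$.

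Apply Reidemeister–Schreier rewriting, with the positive permutation braids as transversal. This writes $\beta$ as a product of at most $|\beta|$ conjugates of elements $\sigma_j^{\pm2}$ by permutation braids. Each is a full twist along an arc that is monotone in the direction of $\rho$.

Thus $h_P=g\,t_Z^{\pm n}$, where $g$ is a product of $O(|\beta|+p)$ twists $t_\gamma^{\pm1}$. Each $\gamma$ misses $Z$ and meets each $\alpha_i$ in $O(1)$ points.

Let $\mathcal V$ be the set of components of $h_TZ$ and $h_T^{-1}Z$. By (2), each is some $z_j$ with at most four detours. So members of $\mathcal V$ meet one another, and each $\gamma$, in $O(1)$ points.

By (T5) and (T6a), both $d_{z_j}(\mathcal V,\mathcal V)$ and $d_{z_j}(\mathcal V,t_\gamma^{\pm1}\mathcal V)$ are $O(1)$. All these twists fix $z_j$. The triangle inequality and (T6b) now give

$$d_{z_j}(h_P^{-1}h_T^{-1}Z,\;h_TZ)\ge n-O(|\beta|+p).\qquad\square$$

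Fix such a $C_0$.

## 4. Recognizing twist regions on the fiber

The first lemma is a ping-pong argument based on Behrstock's inequality.

**Lemma 3.** *Let $b$ be an essential arc such that $b,hb,\dots,h^{\ell-1}b$ pairwise miss each other. Then $h^kb$ misses $Z$ for at least $\ell-2p-1$ consecutive integers $k$. Also, every $h$-periodic essential closed curve misses $Z$.*

*Proof.* Let $b$ be any essential arc or curve. Say that $w=h^kz_j$ has *level* $k$, and put $w^\pm=h^{k\pm1}Z$. If $b$ crosses $w$, call $b$ *late* at $w$ if $d_w(b,w^-)\ge11$, and *early* at $w$ if $d_w(b,w^+)\ge11$. By Lemma 2, at least one of these holds.

Suppose $b$ is late at $w=h^kz_j$, and let $v=h^{k-1}z_{j'}$ with $|j-j'|\le1$. Then $d_w(b,v)\ge10$. So $b$ crosses $v$, and (T6c) gives $d_v(b,v^+)\le5$. In particular $b$ is late at $v$. Iterating, and arguing symmetrically for earliness, we obtain:

- (i) If $b$ is late at a curve of level $k$, then $b$ crosses every $v$ of level at most $k-p$, and $d_v(b,v^+)\le5$.
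- (ii) If $b$ is early at a curve of level $k$, then $b$ crosses every $v$ of level at least $k+p$, and $d_v(b,v^-)\le5$.

We claim that the late levels are bounded above. Otherwise (i) applies to every $v$. The curve $u=h^{-1}z_1$ is early at $z_1$. So by (ii), every $v=h^kz_1$ with $k\ge p$ crosses $u$ and satisfies $d_v(b,u)\ge40$. These curves $v$ are distinct, since otherwise $z_1$ would be periodic and $u$ would be one of them. This contradicts (T6d).

Likewise the early levels are bounded below. A periodic curve is therefore never late or early, so it misses $Z$.

Now let $b$ be the given arc. Let $k^-$ be its last late level and $k^+$ its first early level. Then $b$ misses all curves at levels strictly between them. If either level does not exist, we are done.

Otherwise put $k=k^--p$ and $k'=k^++p$. The conclusions of (i) and (ii) cannot hold at the same curve, so $k<k'$. They also give $d_{z_1}(h^{-k}b,h^{-k'}b)\ge40$, so these two arcs cross. Hence $k'-k\ge\ell$, and $k^+-k^--1\ge\ell-2p-1$. $\square$

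**Lemma 4.** *Let $\Lambda\ge1$, and let $b$ be an essential arc or closed curve such that $h^kb$ misses $Z$ for $|k|\le\Lambda+1$. Then $hb\simeq h_Tb$, and $b$ can be isotoped into a regular neighbourhood of*

$$\partial F\ \cup\ \bigcup\{a_{i,k}:\ \Lambda+2\le k\le N_i-\Lambda-1\}.$$

*Proof.* Fix $|k|\le\Lambda$ and put $u=h^kb$.

*Step 1: $u$ misses $E_1$, and $h_Pu$ misses $E_0$.* We know that $u$ misses both $Z$ and $hZ=t_{E_1}Z$. Every $e_{i,1}$ crosses $Z$, so (T5) shows that $u$ misses $E_1$. The same argument applies to $hu$. Therefore $h_Pu=h_T^{-1}hu$ misses $E_0$.

*Step 2: for each $j$, $u$ misses one of $\hat x_j,\hat y_j$.* Give the interior of $F$ a complete finite-area hyperbolic metric and straighten everything. Each disc of $T_i$ becomes an ideal polygon with sides $0,1,\dots,N_i-1$, attached to $P$ along side $0$.

Let $\gamma$ be a lift to $\mathbb H^2$ of $\hat x_j$ or $\hat y_j$. On its *inner* side lies a lift of the pair of pants bounded by $\hat x_j,\hat y_j,z_j$. On its *outer* side lies a bi-infinite row of polygons $\Pi_\nu$, one for each lift of an arc $\alpha_i$ crossing $\gamma$.

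Number the polygons so that sides $1,\dots,N_i-1$ of each occur in the direction of increasing $\nu$. This direction is determined by the orientation of $F$, in the same way at every hole. Use it to order the points at infinity on each side of $\gamma$.

Let $I_\nu$ and $I'_\nu$ be the open intervals at infinity cut off by sides $1$ and $N_i-1$ of $\Pi_\nu$. Then

$$I_\nu<I'_\nu<I_{\nu+1}.$$

For each $\nu$, a lift of $e_{i,1}$ and a lift of $e_{i,0}$ cross $\gamma$, with outer endpoints in $I_\nu$ and $I'_\nu$ respectively. On the inner side, both follow $\alpha_i$ across the same lift $\tilde z_\nu$ of $z_j$.

Let $H$ be the lift of $h_P$ that fixes all the $\Pi_\nu$. Since $h_P$ twists once about the hole curve, $H\tilde z_\nu=\tilde z_{\nu\pm r}$, where $r\in\{1,2\}$ is the number of arcs $\alpha_i$ ending at this hole. The signs for $\hat x_j$ and $\hat y_j$ are opposite. Choose the hole with sign $+$.

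Suppose a lift $\tilde u$ of $u$ crosses $\gamma$. It crosses no lift of $z_j$, so its inner endpoint lies between $\tilde z_\nu$ and $\tilde z_{\nu+1}$ for some $\nu$. It crosses no lift of $E_1$, so its outer endpoint lies in or before $I_{\nu+1}$. The outer endpoint of $H\tilde u$ then also lies in or before $I_{\nu+1}$.

On the other hand, the inner endpoint of $H\tilde u$ lies after $\tilde z_{\nu+r}$, and $H\tilde u$ crosses no lift of $E_0$. So its outer endpoint lies in or after $I'_{\nu+r}$. This contradicts $I_{\nu+1}<I'_{\nu+r}$.

*Step 3: $u$ misses both hole curves.* Say it misses $\hat y_j$. If it crossed $\hat x_j$, it would contain an essential arc of the pair of pants with both ends on $\hat x_j$. Such an arc separates $\hat y_j$ from $z_j$. It would therefore meet $e_{i,1}$ for any $\alpha_i$ ending on $y_j$, contrary to Step 1.

*Step 4: filling.* We use a standard fact. Suppose curves in minimal position have a connected union that carries the fundamental group of an incompressible subsurface $Y\subset\operatorname{int}F$. Then an essential arc or curve missing all of them can be isotoped off $Y$.

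Any two of the curves $z_j,\hat x_j,\hat y_j,e_{i,k}$ can be drawn meeting at most once, so they are in minimal position. The union of $Z$, the hole curves and $E_1$ is connected. It carries the fundamental group of $P$ with band $1$ of each $T_i$ attached. So $u$ can be isotoped off the support of $h_P$, and $hu\simeq h_Tu$.

It follows that $h^kb\simeq h_T^kb$ for $|k|\le\Lambda$. By Step 1, $b$ misses $E_k$ for $1-\Lambda\le k\le1+\Lambda$. Together with $Z$ and the hole curves, these curves carry the fundamental group of $P$ with bands $-\Lambda,\dots,\Lambda+1$ of each $T_i$ attached. That surface is $F$ cut along the arcs in the statement, and the lemma follows. $\square$

**Corollary 5.** *Every $J(N)$ is hyperbolic.*

*Proof.* By Lemmas 3 and 4, with $\Lambda$ large, every $h$-periodic essential curve is boundary-parallel. So $h$ is pseudo-Anosov, and Thurston's hyperbolization theorem for mapping tori applies [Ot]. $\square$

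**Proposition 6.** *Suppose $F$ meets a ball in the standard surface of a parallel twist region with $\ell\ge2\Lambda+2p+4$ crossings, with cocores numbered as in (1). Then there are $s,i,k$ such that*

$$h^sb_0\simeq a_{i,k},\qquad h^sb_1\simeq a_{i,k+1},\qquad N_i\ge2\Lambda+3.$$

*Proof.* By Lemma 3, some $b=h^sb_0$ satisfies the hypothesis of Lemma 4. By (1), $b$ misses $hb$, and

$$b\cdot\operatorname{var}(b)=\pm1,\qquad b\cdot\operatorname{var}(hb)=0. \tag{3}$$

The lifts of all the $a_{i,k}$ form a graph whose vertices are cusp points of $\partial\mathbb H^2$. This graph is a forest. Indeed, a cycle would enclose finite area, whereas $F$ cut along these arcs is homeomorphic to $P$, so its lifts have infinite area.

By Lemma 4, a lift of $b$ joins the ends of a nonempty reduced path in this forest. The path uses only edges $a_{i,k}$ with $\Lambda+2\le k\le N_i-\Lambda-1$. We show that it has just one edge.

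At each vertex, number the edges by consecutive integers in the direction of $\partial F$. The ends of $a_{i,1},\dots,a_{i,N_i-1}$ occur in consecutive runs, all in the same direction, which we take to be increasing. A lift of $h_T$ fixing the vertex advances each edge of our path at that vertex by one.

Suppose the path uses edges numbered $\lambda<\lambda'$ at an interior vertex. The path of some lift of $hb\simeq h_Tb$ then uses edges $\lambda+1$ and $\lambda'+1$ there. If $\lambda'-\lambda\ge2$, these four edges interleave. The endpoints of the two paths then link, so $b$ crosses $hb$, a contradiction.

Hence $\lambda'=\lambda+1$ at every interior vertex. So the path stays in a single $T_i$, and it turns only around corners of the two discs of $T_i$. We now drop the index $i$.

Orient the $a_k$ as the boundary of the first disc. Consecutive arcs meet head to tail at the corners of both discs, so the path traverses its edges coherently. Up to sign, therefore, $[b]=\sum_k\mu_k[a_k]$, where $\mu_k\ge0$ is the number of edges of type $a_k$ in the path.

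Orient the $e_k$ so that $a_k\cdot e_k=1$ and $a_{k-1}\cdot e_k=-1$. We have $\operatorname{var}(a_k)=\pm e_{k+1}$ and $h_*[a_k]=\pm[a_{k+1}]$, with signs independent of $k$ by rotational symmetry. Thus (3) becomes

$$\sum_k(\mu_{k+1}-\mu_k)^2=2,\qquad\sum_k\mu_k\mu_{k+1}=\sum_k\mu_k\mu_{k+2}.$$

The first equation says that $(\mu_k)$ is the indicator function of an interval, of length $r\ge1$ say. The second says $r-1=\max(r-2,0)$, so $r=1$. Hence $b\simeq a_{i,k}$, and the range of $k$ gives the remaining claims. $\square$

## 5. Minimal diagrams of $J(N)$

Put $\Lambda=C_1m$, with $C_1$ large. In the next two lemmas, assume all $N_i\ge\Lambda$ and write $X=|N|$. Let $D$ be a minimal diagram of $J(N)$, with the induced orientation and with $c$ crossings.

The diagram $D$ is connected and has no nugatory crossing. Comparison with $D_0$ gives $c\le X+m$. If $D$ has $s$ Seifert circles, then $c-s\ge d(J(N))=X-1$. Hence

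$$X\le c\le X+m,\qquad s\le m+1. \tag{4}$$

**Lemma 7.** *$D$ has a twist region with $\ell=\Omega(X/m)$ crossings. If $\ell>m+2$, the region is parallel.*

*Proof.* Let $\delta=-A^2-A^{-2}$, and let $e$ be the cup-cap tangle. In the bracket skein module,

$$\delta\,\sigma^{M}=A^{M}(\delta-e)+(-A^{-3})^{M}e.$$

This is a basic case of the substitution rules of [DHH]. Applying it to the $2p$ twist regions of $D_0$ gives

$$\delta^{2p}\langle D_0\rangle=\sum_{S\subseteq\{1,\dots,2p\}}\pm A^{X-4\sum_{i\in S}N_i}\,Q_S(A),$$

where all exponents in the Laurent polynomials $Q_S$ are $O(m)$.

For the full set $S$, $Q_S$ is the bracket of a link diagram. It is nonzero, since its value at $A=1$ is plus or minus a power of $2$. Every other term is shifted upward from this one by at least $4\Lambda$. For $C_1$ large, the lowest degree of $\langle D_0\rangle$ is therefore $-3X+O(m)$.

The writhe of $D_0$ is $X+O(m)$, so the Jones polynomial has lowest degree $-6X+O(m)$. Applying (T4) to $D$ gives $4c+2s_B\ge6X-O(m)$. By (4),

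$$c-s_B=O(m).$$

Consider the connected graph whose vertices are the all-$B$ circles of $D$ and whose edges are the crossings. Since no crossing is nugatory, every vertex has degree at least $2$. For the same reason, a circle of degree $2$ has both crossings on the same side, so it bounds a bigon face.

This graph is either a cycle or the union of at most $3(c-s_B)$ paths whose interior vertices have degree $2$. The cycle, or the longest path, is a twist region with $\Omega(X/m)$ crossings. If it is not parallel, its bigons are Seifert circles, and (4) gives $\ell-1\le m+1$. $\square$

**Lemma 8.** *If $D$ has a parallel twist region with $\ell>m$ crossings, then some taut surface contains the standard surface of at least $\ell-m$ consecutive crossings of that region.*

*Proof.* Let $L_x$ be the link obtained by shortening the region to $x$ crossings, and put $d_x=d(L_x)$. Then $d_\ell=X-1$. Seifert's algorithm gives $d_0\le c-\ell-1\le X+m-\ell-1$.

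Suppose $d_0>d_1>\dots>d_y$ with $1\le y\le\ell$. By (T1), $d_{x+1}\le\max(d_{x-1},d_x+1)$. Induction gives $d_x\le d_0+x-2y$ for $x\ge y$. Taking $x=\ell$ yields $2y\le m$.

Consecutive values $d_x$ have opposite parity, because the number of components changes by one. So $d_x>d_{x-1}$ for some $x\le m/2+1$.

By (T2), some taut surface for $L_x$ contains the half-twisted band at a crossing of the region. Replace this band by $\ell-x+1$ parallel ones. The result is a Seifert surface for $L_\ell$ with $-\chi=d_x+\ell-x$.

Since $d_x>d_{x-1}$, (T1) gives $d_{x+1}=d_x+1$, and inductively $d_\ell=d_x+\ell-x$. So this surface is taut. $\square$

**Theorem 9 (transfer theorem).** *If every $N_i\ge C_2m^2$, then there is a vector $N'$ with all entries odd and at least $3$ such that*

$$c(J(N))-|N|\ \ge\ c(J(N'))-|N'|.$$

*Proof.* First suppose only that all $N_i\ge\Lambda$ and $|N|\ge C_2m^2$, with $C_2$ large. Take a minimal diagram $D$. By Lemmas 7 and 8 and (T3), $D$ has a parallel twist region with at least $2\Lambda+2p+4$ crossings whose standard surface lies on the fiber. So Proposition 6 applies.

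Cutting the fiber along $b_0$, or along $b_0$ and $b_1$, removes one or two crossings from $D$. The monodromy is realized by an ambient isotopy of $S^3$. So the same links arise from cutting along $a_{i,k}$, or along $a_{i,k}$ and $a_{i,k+1}$. These cuts replace $N_i$ by $N_i-1$ or $N_i-2$.

We have found an index $i$, with $N_i\ge\Lambda+2$, such that for both $r=1$ and $r=2$, lowering $N_i$ by $r$ lowers the crossing number by at least $r$.

Now start from the given $N$ and repeat this step, taking $r=1$ if $N_i$ is even and $r=2$ if $N_i$ is odd. All entries stay at least $\Lambda$, and $c(J(N))-|N|$ never increases. Stop when $|N|<C_2m^2$. By then every entry has been lowered at least once, so every entry is odd. $\square$

## 6. The reduction

### A hard graph problem

An *anchored drawing* of a graph is a drawing in a disc $\Delta$ in which specified vertices, the *anchors*, occupy specified points of $\partial\Delta$. We use the following form of a theorem of Cabello and Mohar [CM, Theorem 2.1 and Lemmas 2.2, 2.5].

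**(T7)** From a SAT formula one can construct in polynomial time an integer $k_0$ and two vertex-disjoint connected anchored graphs, $R$ (red) and $B$ (blue), each embedded in $\Delta$. The integer $k_0$ is polynomially bounded, and the following hold.

- If the formula is satisfiable, homeomorphisms of $\Delta$ fixing $\partial\Delta$, applied separately to $R$ and $B$, produce a drawing with $k_0$ crossings.
- Otherwise every anchored drawing of $R\cup B$ has more than $k_0$ crossings.

Here we have replaced their polynomially bounded edge weights by parallel edges. Their two graphs are grids with unique anchored embeddings, and their drawing for a satisfiable formula embeds both. This gives the first assertion in the stated form.

Form a graph $\Gamma$ by adding, outside $\Delta$, a wheel whose rim passes through the anchors in order. Give every wheel edge multiplicity $2k_0+1$.

In a drawing of $\Gamma$ with at most $k_0$ crossings, some copy of the wheel is uncrossed. Any part of $R\cup B$ in a triangular face of this wheel is attached only at two consecutive anchors, so it can be moved into the face bounded by the rim. This gives an anchored drawing with at most $k_0$ crossings. So for an unsatisfiable formula, every drawing of $\Gamma$ has more than $k_0$ crossings.

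### A link of rings

The use of weighted rings and linking numbers here adapts ideas from [MSS].

Superimpose the given embeddings to obtain a polygonal drawing of $\Gamma$ in general position. Choose a monotone polygonal line that passes through every vertex and crosses every edge, and straighten it to the $x$-axis. Subdivide the edges where they cross this line. The resulting graph $\Gamma'$ has polynomial size.

Give the original vertices weight $w_u=4k_0+4$ and call them *heavy*. Give the new vertices weight $1$ and call them *light*.

For each vertex $u$ of $\Gamma'$, draw a *ring*: the boundary of a thin neighbourhood of $u$ and its half-edges. Adjacent rings overlap in two crossings at the midpoint of their common edge.

**Lemma 10.** *The crossings can be chosen so that red passes over blue, adjacent rings have linking number $\pm1$, and the rings form a closed pure braid about the $x$-axis $U$.*

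*Proof.* Orient the rings clockwise. Each meets the $x$-axis twice.

Every light vertex has exactly one edge above the axis, and no two heavy vertices are adjacent. So the upper edges form disjoint stars. No star contains both red and blue edges. Assign angles $\theta_e\in(-\pi/2,\pi/2)$ to the upper edges, increasing clockwise within each star and smaller on blue stars than on red stars.

Let $\theta$ increase from $-\pi/2$ to $\pi/2$ along the upper arc of each ring. Keep it close to $\theta_e$ along the half-edge of $e$, and equal to $\theta_e$ at its tip. Treat the lower arcs in the same way, with angles in $(\pi/2,3\pi/2)$ and with red before blue.

Lift each point $(x,y)$ to a height $z$ with $\arg(y+iz)=\theta$. Each ring now winds once monotonically around $U$, and red passes over blue. Adjacent rings meet their two crossings in opposite orders, so each passes over the other once. $\square$

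Non-adjacent rings have linking number $0$. Put

$$\kappa=2\sum_{uv\in E(\Gamma')}w_uw_v+4k_0.$$

**Lemma 11.** *Suppose the formula is unsatisfiable. Take any link diagram with components indexed by $V(\Gamma')$ in which adjacent components have nonzero linking number. Let $\operatorname{cr}(u,v)$ count the crossings between components $u$ and $v$. Then*

$$\sum_{u<v}w_uw_v\operatorname{cr}(u,v)\ge\kappa+4.$$

*Proof.* Adjacent components cross at least twice. If the inequality fails, non-adjacent pairs contribute less than $4k_0+4$. Then heavy components meet only their neighbours, and there are fewer than $4k_0+4$ crossings between non-adjacent light components.

Mark one crossing for each adjacent pair. On each light component, choose one of the two arcs between its two marks, uniformly and independently. For each edge $uv$ of $\Gamma$, the chosen arcs form a path from component $u$ to component $v$.

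A crossing between non-adjacent light components lies on both chosen arcs with probability $1/4$. So for some choice, the paths of distinct edges cross at most $k_0$ times in total.

Shorten each path to a simple one that meets the heavy components only at its ends. The projections of the heavy components are disjoint connected plane graphs. Contract a spanning tree in each and delete its remaining edges. This draws $\Gamma$ with at most $k_0$ crossings, a contradiction. $\square$

### The knot

Let $W\ge2$ be an integer, to be chosen below. Replace ring $u$ by $Ww_u$ flat parallel copies. The result is the closure of a pure braid $\beta$ on $p=W\sum_uw_u$ strands. A word for $\beta$ can be computed in time polynomial in $W$ and the size of the formula. Take $\rho$ in the page directly below $U$, running parallel to $U$.

Form $J(N)$ as in Section 3, with every $N_i\ge C_2m^2$.

**Lemma 12.** *If the formula is unsatisfiable, then*

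$$c(J(N))\ge|N|+2np-6p+4(W-1)^2(\kappa+4).$$

*Proof.* By Theorem 9, it suffices to prove this inequality for every vector $N$ with odd entries at least $3$. Take any diagram of such a link $J(N)$.

Each pair $x_j,y_j$ crosses at least $2n$ times. The pair joined by $\alpha_i$ has linking number at least $(N_i-1)/2-1$, so it crosses at least $N_i-3$ times. These pairs are all distinct, and together they account for at least $|N|+2np-6p$ crossings.

Ring $u$ gives rise to $2Ww_u$ components. Discard the first pair $x_j,y_j$ among them, and choose one of the remaining $2(Ww_u-1)$ components uniformly at random, independently for each $u$. No two chosen components form a pair that we have already counted.

Lemma 11 applies to every such choice. Take expectations and use $Ww_u-1\ge(W-1)w_u$. This gives at least $4(W-1)^2(\kappa+4)$ further crossings. $\square$

**Lemma 13.** *There is a fixed polynomial $q$ in the size of the formula, independent of $W$ and $N$, such that for a satisfiable formula*

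$$c(J(N))\le|N|+2np+4W^2\kappa+qW.$$

*Proof.* Let $\Sigma$ consist of $U$, a thin flat annulus along each ring, and the arcs of $\rho$ outside these annuli, framed by the page. Call $U$ and these arcs *auxiliary*. The complex $\Sigma$ does not depend on $W$ or $N$, and it has a diagram of polynomial size. We first redraw it.

Over $\Delta$, place the red annuli above a horizontal plane and the blue annuli below it. The auxiliary curves pierce this plane polynomially many times. Push the piercing points out of $\Delta$ along disjoint polygonal arcs in the plane. This adds polynomially many auxiliary crossings and twists.

Over $\Delta$ we now have an upper diagram superimposed on a lower one. By the Alexander trick, we may move them independently by homeomorphisms of $\Delta$ fixing the boundary.

Use (T7) to make $R$ and $B$ cross $k_0$ times. Slide along the edges so that all these crossings occur between light rings, away from the overlaps of adjacent rings. Each gives four crossings of annuli. If a crossing of annuli $u,v$ has weight $w_uw_v$, the total weight is now $\kappa$.

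We may still alter the two homeomorphisms inside the faces of $R$ and of $B$, which are discs. A plane graph in a disc can be redrawn, fixing the boundary, with polynomially many straight segments. Two such graphs can therefore be superimposed with polynomially many crossings. Do this first in the faces of $R$, for the upper diagram against $B$. Then do it in the faces of $B$, for the lower diagram against the whole upper diagram.

The resulting diagram of $\Sigma$ has flat annuli whose crossings have total weight $\kappa$. It has polynomially many crossings and twists involving auxiliary curves.

Now draw $J(N)$ along this diagram. Annulus $u$ carries $2Ww_u$ parallel strands, and each auxiliary arc carries two of the $\alpha_i$. The plumbing along $\alpha_i$ is drawn by pulling a two-strand finger along $\alpha_i$ and inserting the twist region at its end. The crossings are:

- $4W^2\kappa$ where annuli cross;
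- $2np$ from the $n$ full twists in each pair $x_j,y_j$;
- $|N|$ in the inserted twist regions;
- $O(p)$ where $\rho$ runs across the annuli, since there each $\alpha_i$ passes only $O(1)$ strands and other arcs;
- $O(W\max_uw_u)$ for each auxiliary crossing or twist.

The last two contributions are at most $qW$ for a suitable polynomial $q$. $\square$

*Proof of Theorem 1.* Put

$$W=q+8(\kappa+4)+6\sum_uw_u+\mu.$$

Choose each $N_i$ from $\{C_2m^2,\,C_2m^2+1\}$, with exactly $\mu-1$ entries odd. Then $K=J(N)$ is fibered and has $\mu$ components. It is hyperbolic by Corollary 5.

The diagram $D_0$ of $K$ and the integer

$$k=|N|+2np+4W^2\kappa+qW$$

can be computed in polynomial time.

If the formula is satisfiable, Lemma 13 gives $c(K)\le k$. If it is not, Lemma 12 gives

$$c(K)-k\ \ge\ 16W^2-W\Big(q+8(\kappa+4)+6\sum_uw_u\Big)\ \ge\ 15W^2.$$

Finally, $D_0$ has $t\le W^{O(1)}$ crossings. So $15W^2\ge t^\varepsilon$ for an absolute constant $\varepsilon>0$. $\square$
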